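\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defin}[theorem]{Definition}
\newcommand{\bdd}{\partial}
\newcommand{\Ss}{\Sigma}

\title{Unknotting tunnels and Seifert fibered surgeries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K\subset S^3$ be a hyperbolic knot with an unknotting tunnel. We show that a Dehn surgery on $K$ can produce a Seifert fibered space only if its slope is an integer. This proves Gordon's integrality conjecture for knots of tunnel number one.

The meridian of the tunnel bounds a disk both before and after the surgery, and the proof compares the slopes of the waves based there. One consequence is that the only non-integral exceptional surgeries on these knots are the toroidal ones found by Eudave-Mu\~noz.
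\end{abstract}
\maketitle

\section{Introductory comments}

Gordon conjectured that every Seifert fibered surgery on a hyperbolic knot in $S^3$ is integral; see \cite{Go}. This is what is missing from the classification of non-integral exceptional surgeries. Such a surgery cannot produce a reducible manifold \cite{GL1}, a manifold with cyclic fundamental group \cite{CGLS}, a manifold containing a Klein bottle \cite{GL2}, or a toroidal Seifert fibered space \cite{BZ}. If it produces an essential torus, it is one of the half-integral surgeries of Eudave-Mu\~noz \cite{EM, GL3}. There remain the Seifert fibered spaces over the sphere with three exceptional fibers.

For these, the conjecture has been verified for special families, among them $2$-bridge knots \cite{BW} and alternating knots \cite{Ic}. Issa and McCoy \cite{IM} have restricted the manifolds that could arise. Baker, Gordon and Luecke \cite{BGL} showed that a counterexample whose slope has denominator at least three has tunnel number one or two. Here we prove the conjecture for all knots of tunnel number one and all slopes (Theorem \ref{main}). We know of no earlier proof, even for $(1,1)$-knots. The conjecture for arbitrary knots is not settled here.

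The method comes from Scharlemann and Thompson \cite{ST}. They observed that the waves which a disk leaves on the boundary of a genus two handlebody have a single slope. That slope is very nearly independent of the disk, and it confines every curve that avoids the waves. They used this to move a tunnel onto a Seifert surface. We apply it to the two handlebodies that lie on the tunnel's side of the Heegaard surface, before and after surgery. Disks in the first give waves of meridional slope, and disks in the second give waves of the surgery slope. In a Seifert fibered space there are disks on opposite sides of the surface that meet only twice, and this leaves too little room for two slopes at distance two or more.

The $3$-sphere enters through the wave theorem of Homma, Ochiai and Takahashi \cite{HOT}. Its use to locate a surgery slope is due to Berge \cite{Be} and to Li, Moriah and Pinsky \cite{LMP}, who proved the Berge conjecture for knots of tunnel number one. The labels of Section 3 are those of Osborne and Stevens \cite{OS}.

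\bigskip

We adopt the following conventions.
\begin{enumerate}
\item $\Ss$ is a closed surface of genus two. Curves on it are simple and essential, and any two meet minimally. A {\em meridian} of a handlebody is a curve that bounds a disk in it. A {\em cut system} is a pair of disjoint meridians with connected complement.

\item $U[C]$ is the result of attaching a $2$-handle to the handlebody $U$ along $C$. The distance between slopes is written $\Delta$.

\item The hyperelliptic involution $\iota$ of $\Ss$ preserves every curve up to isotopy. It reverses a non-separating curve and exchanges its two sides.
\end{enumerate}

\section{Waves and their slopes}

Cutting $\Ss$ along a non-separating curve $C$ gives a torus $\Ss_C$ with two holes $C^+$ and $C^-$. Slopes will refer to the torus obtained by filling the holes. If $C$ is a meridian of $U$, the meridian of the solid torus $U-C$ will be called the {\em $U$-slope} at $C$.

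\begin{defin}
A {\em wave} at $C$ is a non-separating arc in $\Ss_C$ with both ends on one hole. Its {\em slope} is that of the loop obtained by closing it up through the hole. A {\em spanning arc} runs from $C^+$ to $C^-$. A system of curves is {\em coherent} with $C$ if all its arcs in $\Ss_C$ are spanning arcs.
\end{defin}

The difference of two spanning arcs is a homology class in the filled torus, so spanning arcs determine points of an affine lattice. Intersection number with a slope $s$ gives them {\em $s$-heights}, defined up to a common constant and sign.

Surgery on $C$ along a wave gives two curves with the slope of the wave. Two disjoint waves of slope $s$, one at each hole, cut $\Ss_C$ into two annuli with these curves as cores. In the universal cover of the filled torus the two waves lift to alternating parallel lines. So a spanning arc that misses the waves has one of two consecutive $s$-heights, and a spanning arc of any other height crosses both waves.

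\begin{lemma}\label{waves}
Let $\Gamma$ be a system of disjoint curves.
\begin{enumerate}
\item The arcs of $\Gamma$ in $\Ss_C$ that do not span are waves, equally many at each hole. If there are any, they have a common slope, which is also the slope of every wave that misses $\Gamma$.
\item If $C$ is a meridian of $U$, every meridian of $U$ that meets $C$ has waves of the $U$-slope. Every other non-separating meridian is parallel to $C$ or has the $U$-slope.
\item Suppose $\Gamma$ has waves of slope $s$, and $\Gamma'$ either has waves of slope $s'$ or is a closed curve of slope $s'$ in $\Ss_C$. Then $|\Gamma\cap\Gamma'|\ge 2\Delta(s,s')$.
\end{enumerate}
\end{lemma}

\begin{proof}
The holes carry equally many ends of arcs, so equally many non-spanning arcs. A separating arc at one hole would confine the other hole to an annulus, leaving no room for an essential arc with both ends there. Waves at different holes close up to loops that meet only where the waves do, so they meet at least as often as the distance between their slopes. This gives (1) and (3). For (2), take an outermost subdisk of the second meridian disk.
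\end{proof}

\begin{lemma}\label{classes}
A family of disjoint spanning arcs has $k\le 4$ parallel classes.
\begin{enumerate}
\item If $k\le2$, the family misses a closed curve in $\Ss_C$. Its slope is the difference of the classes if $k=2$, and is arbitrary if $k=1$.
\item If $k=3$ or $4$, the classes are the vertices of a lattice triangle or parallelogram in which adjacent sides form a basis. The complement of the family consists of rectangles and $k-2$ other disks. The slopes of the waves that miss the family are the directions of the sides of the polygon, and each occurs at both holes.
\end{enumerate}
\end{lemma}

\begin{proof}
Shrink the holes to points and take one arc from each class. This gives a bipartite graph on two vertices with no bigon face. Two edges form an essential circle, whose complement is an annulus. A third edge must cross the annulus and cuts it into a hexagon. A fourth is a long diagonal of the hexagon, and the two resulting squares have no room for a fifth. A wave in a face cuts off one corner, and its slope is the difference of the two edges at that corner.
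\end{proof}

A {\em wave at a cut system} $\alpha=\{\alpha_1,\alpha_2\}$ is an arc in the $4$-holed sphere $\Ss-\alpha$ that has both ends on one side of one curve and separates the two sides of the other.

\begin{lemma}\label{block}
Suppose that, for each $i$, some arc of $\Gamma$ in $\Ss-\alpha$ joins the two sides of $\alpha_i$. Then no wave at $\alpha$ misses $\Gamma$. If moreover $\Gamma$ is a single curve with which $\alpha$ is coherent, then the arcs of $\alpha$ in $\Ss_\Gamma$ form four classes.
\end{lemma}

\begin{proof}
The first statement is immediate. In the second, $\Gamma$ also passes from $\alpha_1$ to $\alpha_2$ and back, so its arcs contain a $4$-cycle through the four holes. Hence every region of $\Ss-(\alpha\cup\Gamma)$ is a disk, and on each side of the cycle some region is not a rectangle. Now apply Lemma \ref{classes}.
\end{proof}

\begin{theorem}[\cite{HOT}]\label{HOT}
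Let $\alpha,\beta$ be cut systems for the two sides of a genus two Heegaard splitting of $S^3$, with $|\alpha\cap\beta|>2$. Then some wave at $\alpha$ misses $\beta$, or some wave at $\beta$ misses $\alpha$.
\end{theorem}

\begin{cor}\label{HOT2}
The conclusion still holds if either or both of $\alpha,\beta$ is a single non-separating meridian, provided some curve of $\alpha$ meets some curve of $\beta$ at least twice. At a single meridian, the wave has the slope of the handlebody in which that meridian bounds.
\end{cor}

\begin{proof}
Add curves to get cut systems with as few intersections as possible, and apply Theorem \ref{HOT}. If the wave were based at an added curve, surgery along it would give a copy of the original meridian together with a better choice of added curve. So it is based at an original curve. If this was a single meridian, the wave encircles one side of the added curve and so has its slope.
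\end{proof}

\section{Seifert pairs}

A separating meridian $D$ of a genus two handlebody $U$ cuts $\Ss=\bdd U$ into one-holed tori $T_1,T_2$. Each $T_i$ contains one non-separating meridian $D_i$. The {\em label} of an oriented arc or curve in $T_i$ is its algebraic intersection number with $D_i$. Disjoint essential arcs in $T_i$ are parallel or have slopes at distance one, and in the latter case their labels are coprime. A meridian that meets $D$ contains an arc of label $0$, cut off by an outermost subdisk.

\begin{defin}
$(D,E)$ is a {\em Seifert pair} for $U$ if $D$ is a separating meridian, $E$ is a curve meeting $D$ twice, and the arcs $e_i=E\cap T_i$ have labels $\pm p$ and $\pm q$ with $p,q\ge2$.
\end{defin}

In $\Ss_E$ the curve $D$ becomes two waves $D^\pm$, based at $E^\pm$. They cut $\Ss_E$ into the annuli $A_i=T_i-e_i$. The cores $h_i$ of these annuli have a common slope $h$. The manifold $U[E]$ is Seifert fibered over the disk, with exceptional fibers of orders $p,q$ and with fiber slope $h$.

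An essential arc of $T_i$ that misses $e_i$ either {\em crosses} $A_i$, from $D^+$ to $D^-$, or {\em returns}, in which case it is parallel to $e_i$. Its label is never $0$. The labels of the arcs crossing $A_1$ are congruent mod $p$, and arcs with equal labels are parallel; similarly for $A_2$ and $q$. The picture in the universal cover shows:
\begin{quote}
$(*)$ A wave or closed curve in $\Ss_E$ whose slope has distance at least $2$ from $h$ contains an arc crossing $A_1$ and an arc crossing $A_2$.
\end{quote}

\begin{lemma}\label{recognize}
Let $C$ be a non-separating meridian of $U$, and let $E$ be a curve coherent with $C$ that has $n\ge2$ arcs in $\Ss_C$. Suppose that $n-1$ of these are parallel, and that the height of the last, for the $U$-slope, differs from theirs by $q\ge2$. Then $E$ belongs to a Seifert pair for $U$ with labels $n$ and $q$.
\end{lemma}

\begin{proof}
Take for $D$ the boundary of a neighborhood of the union of $C$ and a band containing the $n-1$ parallel arcs.
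\end{proof}

Call a curve a {\em power curve} of $U$ if it lies in a one-holed torus cut off by a meridian and has label at least $2$ in absolute value.

\begin{lemma}\label{power}
Suppose $C$ is non-separating and $U[C]$ is irreducible and $\bdd$-irreducible. If a power curve misses $C$, two copies of it bound a separating essential annulus in $U[C]$.
\end{lemma}

\begin{proof}
The power curve is non-separating. It is not parallel to $C$, since $U[C]$ has no lens space summand, so it is essential in $\bdd U[C]$. Two copies of it bound an annulus that cuts off a solid torus, around which the annulus winds at least twice. This annulus is incompressible. If it were $\bdd$-parallel, $U[C]$ would be a solid torus.
\end{proof}

Now let $K$ be a hyperbolic knot with exterior $X$, meridian slope $\mu$, and an unknotting tunnel. Let $H$ be a neighborhood of the knot and tunnel, $W$ the complementary handlebody, $\Ss=\bdd H$, and $R\subset\Ss$ the meridian of the tunnel. Then $X=W[R]$. {\em Until Theorem \ref{main}, suppose that $M=K(r)$ is Seifert fibered and $\Delta(r,\mu)\ge2$.}

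We have $M=V\cup_\Ss W$, where $V$ is the handlebody in which $R$ is a meridian and the $V$-slope at $R$ is $r$. The $H$-slope at $R$ is $\mu$. The dual knot $K^*$ is the core of $V-R$. Three facts will be used repeatedly.

\begin{enumerate}
\item[(F1)] $M$ fibers over the sphere with three exceptional fibers, and contains no Klein bottle. This follows from the finiteness of $H_1(M)$ and the results of \cite{GL1, CGLS, GL2, BZ} recalled in Section 1.

\item[(F2)] $R$ meets every non-separating meridian of $W$ at least twice. Otherwise $X$ would be reducible or $\bdd$-reducible.

\item[(F3)] Let $Z\subset M$ be Seifert fibered over the disk with two exceptional fibers, with $\pi_1(Z)\to\pi_1(M)$ non-trivial. Then $K^*$ cannot be isotoped off $Z$. For otherwise $\bdd Z$ would compress in the hyperbolic manifold $X$, and $Z$ would lie in a ball.
\end{enumerate}

Suppose $(D,E)$ is a Seifert pair for one of $V,W$, and $E$ is a meridian of the other. We write $\nu$ for the slope at $E$ of that other handlebody, and $n=\Delta(\nu,h)$. By (F1), $n\ge2$ and at most one of $p,q,n$ equals $2$. The core of the solid torus with meridian $\nu$ is an exceptional fiber, so it is non-trivial in $\pi_1(M)$.

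By \cite{BCZ, MS} the splitting $V\cup_\Ss W$ is vertical or horizontal. It is {\em vertical} if one handlebody is a neighborhood of two exceptional fibers and an arc that joins them and projects to an embedded arc in the base. The cocore $D$ of the arc, and the disk $E$ that remains of the vertical annulus containing the arc, then give a pair of the kind just described. Either $V$ or $W$ may contain $D$. The next two sections rule out these two possibilities, and Section 6 treats horizontal splittings.

\section{Two exceptional fibers on the side of the tunnel}

In this section $(D,E)$ is a Seifert pair for $V$, and $E$ is a meridian of $W$.

\begin{lemma}\label{oneclass}
No curve that misses $E$ meets $\Ss_R$ in two or more spanning arcs that are all parallel and in no other arcs. In particular, $R$ meets $D$.
\end{lemma}

\begin{proof}
Such a curve $h'$ lies with $R$ in a one-holed torus. The boundary of this torus cuts $V$ into a solid torus $V'$ with meridian $R$ and a neighborhood of $K^*$. So $h'$ is a power curve. Separating essential annuli in $V[E]$ are vertical, so by Lemma \ref{power} the slope of $h'$ at $E$ is $h$. Thus $h'$ winds $n$ times around the solid torus $W-E$. Joining $V'$ to $W-E$ along a neighborhood of $h'$ gives a manifold $Z$ that contradicts (F3).

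If $R$ missed $D$ it would be one of the $D_i$, and $h_i$ would be such a curve.
\end{proof}

The wave theorem may produce its wave at $E$ rather than at $R$. The next lemma shows that we can then exchange $E$ for a better curve of the same kind.

\begin{lemma}\label{exchange}
Suppose a wave $\eta$ at $E$ of slope $\nu$ misses $R$. Then one of the two curves obtained from $E$ by surgery along $\eta$ belongs to a Seifert pair for $V$.
\end{lemma}

\begin{proof}
Say $\eta$ is based at $E^+$. Remove all bigons and half-bigons between $\eta$ and $D$, pushing $R$ ahead of $\eta$ when necessary. This does not increase $|R\cap D|$ or $|R\cap E|$. Then $D$ cuts $\eta$ into two {\em end arcs}, each running from $E^+$ to $D^-$, and {\em middle arcs}, each of which crosses or returns. The arcs lie alternately in $T_1$ and $T_2$.

Since $R$ meets $D$, it contains an arc of label $0$, say in $T_1$. The middle arcs in $T_1$ miss this arc, so they cross $A_1$ and have label $\pm1$. By $(*)$ there is at least one. Draw $D_1$ so that it meets each of them once.

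Call a middle arc in $T_2$ {\em flanked} if both its neighbors are middle arcs. A flanked arc extends along $\eta$ to an arc in $\Ss_{D_1}$ that misses $R$. By Lemma \ref{waves}, $R$ either has waves at $D_1$ with the slope of $D_2$, or is a closed curve of that slope. A flanked arc has non-zero label, so its extension cannot have both ends on one hole. Hence the middle arcs in $T_1$, oriented by $\eta$, all pass through $D_1$ in the same direction. Moreover the labels of the flanked arcs, being heights of their extensions, differ by at most $1$.

\bigskip

{\bf Claim}: We may assume that no flanked arc returns.

\bigskip

{\bf Proof of Claim:} If one does, its neighbors traverse $A_1$ in opposite directions. So $A_1$ has crossing arcs with labels $1$ and $-1$. This forces $p=2$, and hence $q\ge3$.

Then $E$ has two arcs in $\Ss_{D_1}$, one inside $T_1$ and one containing $e_2$, with heights $0$ and $\pm q$. The extension $\gamma$ of the returning arc misses both and has height $\pm q$. By Lemma \ref{classes} a third class would have height prime to $q$, so $\gamma$ is parallel to the second arc of $E$. By Lemma \ref{recognize}, the boundary $D'$ of a neighborhood of $D_1\cup\gamma$ forms a Seifert pair with $E$, with labels $2$ and $q$.

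Since $R$ misses $\gamma$, each of its arcs in the torus containing $D_1$ passes through $D_1$, and does so in one direction only. By Lemma \ref{oneclass}, $R$ meets $D'$. So it has an arc of label $0$ in the other torus, where the label of $E$ is $q\ge3$. Begin again with $D'$ in place of $D$ and the indices exchanged. This proves the Claim.

\bigskip

Now the middle arcs in $T_1$ all traverse $A_1$ in the same direction, and so are parallel. The flanked arcs have labels that are congruent mod $q$ and differ by at most $1$, so they too are parallel. The middle of $\eta$ begins and ends on $D^-$, so the number of crossing arcs is even. Only a middle arc in $T_2$ that is next to an end arc can return. This leaves two cases.

\bigskip

{\bf Case 1:} One end arc lies in each $T_i$, and no arc returns.

\bigskip

Cut $A_1$ along one of its middle arcs. The result is a rectangle whose top reads $D^+,E^+,D^+$ and whose bottom reads $D^-,E^-,D^-$. The end arc runs from the middle of the top to one of the two outer parts of the bottom. The two surgered curves prolong it along $E^+$ in opposite directions, so in one of them it becomes parallel to the middle arcs. Call that curve $E^*$.

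\bigskip

{\bf Case 2:} Both end arcs lie in $T_1$, and exactly one arc returns, with ends on $D^-$.

\bigskip

Let $E^*$ be the surgered curve that joins the two end arcs along a subarc of $e_1$. The resulting arc in $A_1$ has both ends on $D^-$. Suppose it were parallel to the edge of $A_1$ on $E^-$. Then it and the returning arc would each join the first and last points of $E^*$ on $D^-$, and would close up around $E^-$. This is impossible, so the arc is inessential. Push it across $D^-$. This merges the returning arc and an unflanked crossing arc into a single crossing arc.

\bigskip

In both cases $E^*$ has slope $\nu$ and consists of $n$ parallel arcs crossing $A_1$ and $n$ arcs crossing $A_2$. At least $n-2$ of the latter, consecutive along $E^*$, are parallel.

The arcs in $A_2$ form at most two classes, of sizes $c\le n-c$. Following $E^*$ once around rotates its $n$ points on $D^+$ by $\pm c$, and the class of an arc records whether the rotation passes the end of $D^+$. Since $E^*$ is connected, $c$ is prime to $n$. If $c\ge2$ then $n\ge5$, and a run of arcs from one class has length at most $\lceil (n-c)/c\rceil<n-2$. So $c=1$. The labels of the two classes differ by $q$, so Lemma \ref{recognize} applies to $E^*$ and $D_1$.
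\end{proof}

\begin{prop}\label{side1}
No meridian of $W$ belongs to a Seifert pair for $V$.
\end{prop}

\begin{proof}
Suppose otherwise, and choose the pair $(D,E)$ so that $|E\cap R|$ is least. Then
\begin{quote}
$(**)$ no wave at $E$ of slope $\nu$ misses $R$.
\end{quote}
For surgery along such a wave would give two meridians of $W$ that together meet $R$ at most $|E\cap R|$ times. Each meets $R$, by (F2), so Lemma \ref{exchange} would contradict the choice of $E$.

Apply Corollary \ref{HOT2} to $R$ and $E$ in the splitting $S^3=H\cup W$. By $(**)$, some wave at $R$ of slope $\mu$ misses $E$. On the other hand $D$ meets $R$, so it has waves $\omega^\pm$ of slope $r$ at $R^\pm$. If $E$ had waves at $R$ they would have slope $\mu$, and Lemma \ref{waves}(3) would give $|D\cap E|\ge4$. So $E$ is coherent with $R$. Let $k$ be the number of classes of its arcs. Heights will mean $r$-heights.

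\bigskip

{\bf Case 1:} The heights of the arcs of $E$ differ by at most $1$.

\bigskip

If $k\ge3$, then $r$ is the direction of a side of the polygon in Lemma \ref{classes}. So is $\mu$, and hence $\Delta(r,\mu)\le1$. If $k\le2$, then $E$ misses a curve $\ell\subset\Ss_R$ whose slope has distance at most $1$ from $r$. It cannot have slope $r$, since $V[E]$ is $\bdd$-irreducible. So $K^*$ is isotopic to $\ell$ and can be pushed off $V[E]$, contrary to (F3).

\bigskip

{\bf Case 2:} Two of the heights differ by at least $2$.

\bigskip

Then some arc $\gamma$ of $E$ crosses both $\omega^-$ and $\omega^+$. This accounts for all of $D\cap E$. So $D$ has no other waves, and the other arcs of $E$ miss $D$.

The cores of the two annuli $\Ss_R-\omega^\pm$ form a cut system of $V$. Let $a,b$ be the dual basis of $\pi_1(V)$, oriented so that a spanning arc in either annulus reads a positive letter. Name the letters so that $\gamma$ reads $ba^{-1}b$. We may take $a$, $b$, $\gamma$ to have heights $-1,0,1$. By Lemma \ref{classes}, disjoint arcs of height $-1$ that miss $\gamma$ are parallel.

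The remaining arcs of $E$ read a positive word $u$. Since $D$ is a meridian, its two halves, from $\omega^-$ to $\omega^+$, read the same positive word $w$. Let $e_1$ be the part of $\gamma$ between the two waves. Base $\pi_1(V)$ at $\gamma\cap\omega^-$, and close up $e_1$ and $e_2$ along $D$. This gives a basis $\xi,\zeta$ of $\pi_1(V)$ with
\[ \xi^p=wa,\qquad \zeta^q=wbub . \]

Thus $\xi$ and $\zeta$ are positive words ending in different letters. The longest common prefix of $\xi\xi\cdots$ and $\zeta\zeta\cdots$ is $w$. As for any two non-commuting words, this is also the longest common prefix of $\xi\zeta$ and $\zeta\xi$. So the commutator $(\zeta\xi)^{-1}\xi\zeta$ has cyclically reduced length $2(|\xi|+|\zeta|-|w|)$. By Nielsen's theorem \cite[Theorem 3.9]{MKS} this length is $4$. Since $|w|=p|\xi|-1$, we get $|\zeta|=(p-1)|\xi|+1$, and so $\zeta=\xi^{p-1}b$.

It follows that $\xi,b$ is a basis, so $\xi=b^{j-1}a$ for some $j\ge1$. Solving for $u$ gives
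\[ u=a\,\xi^{p-2}\,(b\,\xi^{p-1})^{q-2}. \]
This word begins and ends with $a$. Since $(p,q)\ne(2,2)$, it contains $bb$ unless $j=1$ or $j=q=2$.

If $j=1$, the curve $h_1$ reads $a^p$. It consists of $p$ spanning arcs of height $-1$ that miss $\gamma$, and this contradicts Lemma \ref{oneclass}.

If $j=q=2$, then $u=a(ba)^{p-2}$, so every second arc of $E$ has height $-1$. These arcs form a band. Their initial points and their terminal points fill out complementary intervals of $E\cap R$ along $R$. So the two edges of the band join up to form a curve that misses $E$ and consists of two parallel arcs. Again this contradicts Lemma \ref{oneclass}.

So $u$ contains $bb$. All three heights occur, and $k\ge3$. If $k=4$ the heights are $-1,0,0,1$, and each side of the parallelogram has distance $1$ from $r$. Since $\Delta(r,\mu)\ge2$, we must have $k=3$, with $\mu$ the direction of the side that joins the heights $-1$ and $1$.

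Surgery on $R$ along a wave of slope $\mu$ that misses $E$ now gives a cut system $\{m_1,m_2\}$ of $H$. Here $m_1$ crosses the arcs of height $0$, and $m_2$ crosses the others. The subword $bb$ gives an arc of $E$ joining the two sides of $m_1$. The passage from $\gamma$ to the first letter of $u$ gives one joining the two sides of $m_2$. By Lemma \ref{block} and Corollary \ref{HOT2}, some wave at $E$ of slope $\nu$ misses $m_1\cup m_2$.

By Lemma \ref{block} again, $m_1\cup m_2$ has four classes of arcs in $\Ss_E$. The curve $R$ misses $m_1\cup m_2$ and is coherent with $E$, so its arcs belong to these classes. Hence the wave can be made to miss $R$, contrary to $(**)$.
\end{proof}

\section{Two exceptional fibers opposite the tunnel}

\begin{prop}\label{side2}
No meridian of $V$ belongs to a Seifert pair for $W$.
\end{prop}

\begin{proof}
Suppose $(D,E)$ is such a pair. Now $\beta=\{D_1,D_2\}$ is a cut system of $W$. Since $X=W[R]$ is hyperbolic, $R$ is not parallel to $E$.

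No arc crossing $A_1$ has label $\pm1$. For such an arc would meet just one of the $p$ arcs of $D_1$ in $\Ss_E$. The other $p-1$ would be parallel, and would differ from that one by $h$. By Lemma \ref{recognize}, $D_1$ would then belong to a Seifert pair for $V$, contrary to Proposition \ref{side1}. The same holds for $A_2$.

By Lemma \ref{waves}(2) and $(*)$, $R$ contains an arc crossing each $A_i$. We have just seen that these arcs have labels at least $2$ in absolute value. So by Lemma \ref{block} and Corollary \ref{HOT2}, some wave at $R$ of slope $\mu$ misses $\beta$.

The separating curve $D$ has waves at $R$, of slope $s$ say. Since $|D\cap E|=2$, Lemma \ref{waves} gives $\Delta(s,r)\le1$, and so $s\ne\mu$. As $D$ misses $\beta$, it follows that $\beta$ has no waves at $R$. By Lemma \ref{block} it has four classes of arcs, and the sides of their parallelogram have slopes $s$ and $\mu$. Hence $\Delta(s,\mu)=1$, so $s\ne r$ and $\Delta(s,r)=1$.

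Every wave of $D$ therefore meets $E$. So $D$ has just two waves $\sigma^\pm$ at $R^\pm$, and each contains one point of $D\cap E$. The spanning arcs of $D$ belong to the four classes. We may thus choose a wave $\eta$ of slope $\mu$, based at either hole, that misses $\beta$ and meets $D$ only once, in the wave of $D$ at the opposite hole. For now, base it at $R^+$.

Since $D$ has only two waves, the points of $R\cap D$ form two intervals along $D$, with $k$ points each. In one $R$ enters $T_1$, and in the other it enters $T_2$. The $k$ arcs of $R$ in $T_i$ fall into bands of parallel arcs. There cannot be only one band, for then $R$ would miss a power curve of $W$, contrary to Lemma \ref{power}.

Consider the region of $T_i-R$ that has $\sigma^-$ as an edge. The two edges next to $\sigma^-$ lie on $R^-$. The region is not a rectangle, because the opposite edge would be a second wave at $R^-$. If there are three bands, it is a hexagon and has at most one edge on $R^+$. If there are two bands, it is an octagon and has two edges on $R^+$, one from each band.

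\bigskip

{\bf Case 1:} $R$ misses $E$.

\bigskip

Then $E$ has slope $r$ in $\Ss_R$. Each $e_i$ runs from $\sigma^-$ to $\sigma^+$ inside the region above. The part of $\eta$ in $T_i$ misses $e_i$ if it leaves $\sigma^-$ on the appropriate side of $e_i$. So $\eta$ can be drawn to meet $E$ at most once, and $\Delta(r,\mu)\le1$. This is a contradiction.

\bigskip

{\bf Case 2:} $R$ meets $E$.

\bigskip

Then $E$ has exactly two waves at $R$, both of slope $r$. The one at $R^+$, which we call $\omega$, meets $D$ only once, in $\sigma^-$. The curve $R$ crosses $e_1$ always in one direction, and $e_2$ always in the other.

In each $T_i$, both $\omega$ and $\eta$ run from $\sigma^-$ to an edge on $R^+$. If they ran to the same edge in either torus, they could be made disjoint, giving $\Delta(r,\mu)\le1$. So each $T_i$ contains exactly two bands: $B_i$, met by $\omega$, and $B_i'$, met by $\eta$. Let $w_i$ be the number of arcs in $B_i$.

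The arc $e_i$ has its ends on $\sigma^\pm$, so whenever it enters a band it crosses the whole band. Some arc of $R\cap T_i$ misses $e_i$, so $e_i$ misses $B_i'$. The label of $B_i'$ is therefore at least $2$ in absolute value. The label of $B_i$ is prime to it, hence non-zero.

A stretch of $R$ that passes from $B_1$ to $B_2$, or from $B_2$ to $B_1$, contains a wave at $E$. This wave has slope $\nu$, so by $(*)$ it contains an arc of $B_1'$ and an arc of $B_2'$. Hence each $B_i'$ has at least two arcs, and no arc of $B_1$ is adjacent along $R$ to an arc of $B_2$.

Number the points of each interval of $R\cap D$ from $1$ to $k$, from left to right, where $R^+$ is the left side of $R$. The two bands in $T_i$ exchange their order between entry and exit. By the last paragraph, $B_1$ and $B_2$ both enter on the left or both enter on the right. Applying $\iota$ and renaming $R^\pm$ if necessary, we may assume they enter on the left. So $T_i$ carries entry point $x$ to exit point $x-w_i$ mod $k$, and $B_i$ enters at $1,\dots,w_i$. The edges of the octagon in $T_i$ are, in order:
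\[ \sigma^+,\quad B_i^+,\quad \text{an arc of }D,\quad B_i'^-,\quad \sigma^-,\quad B_i^-,\quad \text{an arc of }D,\quad B_i'^+ . \]
Here $B^+$ and $B^-$ denote the left and right edges of a band $B$. The list traverses left edges from entry to exit, and right edges from exit to entry.

\bigskip

{\bf Claim}: $w_1=1$ or $w_2=1$.

\bigskip

{\bf Proof of Claim:} Arrange that the disks bounded by $E$ and $R$ in $V$ meet only in arcs, which we call chords. Since $E$ has just two waves, the chords are parallel in the disk bounded by $E$. So the $t$-th point of $R\cap e_1$, counted from $\sigma^-$, is joined to the $t$-th point of $R\cap e_2$. Now $e_i$ crosses $B_i$ some number of times, always from left to right. Hence the $x$-th arc of $B_1$ is joined to the $y$-th arc of $B_2$ exactly when $x\equiv y$ mod $d$, where $d=\gcd(w_1,w_2)$.

Put $m=w_1+w_2$. Divide $R$ into $k$ steps, each passing through $T_1$ and then $T_2$, and name each step by its entry point in $T_1$. Step $x$ is followed by step $x-m$. Since $B_1$ and $B_2$ are not adjacent along $R$ and $R$ is connected, $m<k$. The arcs of $B_1\cup B_2$ lie one in each of the steps $1,\dots,m$, and the components of the graph of chords are the residue classes mod $d$.

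The map $x\mapsto x+1$ rotates the steps along $R$, and step $m+1$ immediately precedes step $1$. So $x\mapsto x+1$ mod $m$ preserves the cyclic order of the steps $1,\dots,m$ along $R$. If $d>1$, two residue classes therefore alternate along $R$. Each has at least two members and is connected by chords. This is impossible, since the chords are disjoint in the disk bounded by $R$.

So $d=1$, and the complete bipartite graph $K_{w_1,w_2}$ embeds in a disk with its vertices on the boundary. Such a graph contains no $K_{2,3}$. This proves the Claim.

\bigskip

Say $w_1=1$. Let $b_i$ and $b_i'$ be the leftmost arcs of $B_i$ and $B_i'$. Then $b_2'$ immediately precedes $b_1$ along $R$, and $b_1'$ immediately precedes $b_2$. The wave $\eta$ joins a point of $b_1'$ to a point of $b_2'$. It divides $R$ into an arc $J_1$, containing $b_1$ and the initial part of $b_1'$, and an arc $J_2$, containing $b_2$ and the initial part of $b_2'$.

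From the order of the edges of the octagon, the first point of $R\cap e_1$ is the last point of $E$ along $b_1$. The first chord joins this point to $b_2$. All the other chords begin earlier on $b_1$, and so end on the part of $R$ that leads from $b_2$ to $b_1$. Hence $B_2\subset J_2$. Also $B_1=b_1\subset J_1$.

The curve $D_i$ meets $B_i$, so some arc of $D_i$ in the octagon leaves the edge $B_i^-$. It must end on $R^+$, and it misses $\eta$. So it ends on the initial part of $b_i'$. Both its ends therefore lie on $J_i$.

Surgery on $R$ along $\eta$ gives a cut system $\{m_1,m_2\}$ of $H$, with $m_i$ made from $J_i$. It is coherent with $\beta$. We have just found an arc of $D_i$ joining the two sides of $m_i$, for each $i$. Moreover an arc of each $B_i'$ survives the surgery, and it contains a subarc joining the two sides of $D_i$. By Lemma \ref{block}, neither cut system has a wave that misses the other. This contradicts Theorem \ref{HOT}.
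\end{proof}

\section{Horizontal splittings, and the theorem}

A genus two splitting is {\em horizontal} if $\Ss$ is the union of two pages of an open book whose binding is a Seifert fiber and whose page $F$ is a one-holed torus transverse to the fibers. The monodromy is then freely isotopic to a rotation of a flat torus. By (F1) its order is $6$, $4$ or $3$. Its fractional Dehn twist coefficient $\tau$ is a reduced fraction with that denominator, and the numerator is, up to sign, the order of the binding as an exceptional fiber.

\begin{prop}\label{horizontal}
The splitting $V\cup_\Ss W$ is not horizontal.
\end{prop}

\begin{proof}
Suppose it is. If $|\tau|<1$, the orders of the exceptional fibers are $(2,3,5)$, $(2,4,3)$ or $(3,3,2)$. The trace of the monodromy gives $|H_1(M)|\le3$, so $|r|\le3/2$ and $\pi_1(M)$ is finite. Then $K$ is an L-space knot with $2\,\mathrm{genus}(K)-1\le|r|$, by \cite{OSz1, OSz2}. So $K$ has genus one and is a trefoil \cite{Gh}, a contradiction. Thus $|\tau|>1$.

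Write $\Ss=F_0\cup(\mathbb{R}/\mathbb{Z}\times[0,1])\cup F_1$. Here each $F_i$ is the flat torus with a tiny hole, the coordinate in $\mathbb{R}/\mathbb{Z}$ is the direction of an arc leaving the hole, and the core $c$ of the annulus is the binding. Draw each curve that meets $c$ with straight arcs in the $F_i$, parallel arcs being very close together, and with straight {\em segments} in the annulus. The {\em twist} of a segment is the change along it in the angular coordinate.

Two curves drawn in this way meet minimally if they have no parallel arcs in either $F_i$. Indeed, a bigon that left the annulus would contain a bigon, a half-bigon or a parallelism between straight arcs in some $F_i$.

Both handlebodies are products $F\times I$, so each essential arc of $F$ gives a {\em vertical} meridian of each. It has two segments, half a turn apart and oppositely directed. Their twist is $0$ for $V$ and, with a suitable sign convention, $\tau$ for $W$. Two disjoint non-parallel arcs give a cut system.

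The meridian $R$ meets $c$, since each $F_i$ is incompressible in $V$. Let $\varsigma$ be one of its segments. Then $\iota(\varsigma)$ is another, half a turn away and oppositely directed.

\bigskip

{\bf Claim}: Suppose the twist of $\varsigma$ differs by more than $1/2$ from that of the vertical meridians of one handlebody. Then that handlebody has a vertical cut system $\{E,E'\}$ such that
\begin{enumerate}
\item each side of $E$ is joined to each side of $E'$ by an arc of $R$, and
\item $E$ has a wave at $R$ parallel to a wave of $c$.
\end{enumerate}

\bigskip

{\bf Proof of Claim:} The directions of arcs are dense. So we can choose $E$ and $E'$, with no arcs parallel to arcs of $R$, such that $\varsigma$ crosses both segments of $E$ in succession. In between it crosses one segment of $E'$. This gives arcs of $R$ from one side of $E$ to both sides of $E'$, and $\iota$ supplies the other two arcs in (1).

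One segment of $E$ crosses both $\varsigma$ and $\iota(\varsigma)$. So it crosses two adjacent, oppositely directed segments of $R$. The subarc of $E$ between them is parallel to the subarc of $c$ between them, which is a wave. This proves the Claim.

\bigskip

When (1) holds, $R$ misses no essential arc of $\Ss-(E\cup E')$ with both ends on one hole. A meridian that meets a cut system of its own handlebody contains such an arc. So the hypothesis of the Claim fails for $V$, and $\varsigma$ has twist at most $1/2$ in absolute value. Since $|\tau|>1$, the hypothesis holds for $W$.

By (1) and Corollary \ref{HOT2}, some wave at $R$ of slope $\mu$ misses $E$. By (2), the waves of $c$ at $R$ then have slope $\mu$. But a vertical meridian of $V$ other than $R$ meets $c$ only twice, and it either has waves of slope $r$ at $R$ or is a curve of slope $r$. So Lemma \ref{waves}(3) gives $\Delta(r,\mu)\le1$, a contradiction.
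\end{proof}

Propositions \ref{side1} and \ref{side2} show that the splitting is not vertical, and Proposition \ref{horizontal} shows that it is not horizontal. So the assumption made in Section 3 is false, and we have proved:

\begin{theorem}\label{main}
Let $K\subset S^3$ be a hyperbolic knot of tunnel number one. If a non-trivial surgery $K(r)$ is Seifert fibered, then $r$ is an integer.
\end{theorem}

\begin{cor}
Let $K\subset S^3$ be a hyperbolic knot of tunnel number one, and let $r$ be a non-integral rational slope. Then $K(r)$ is hyperbolic, unless $K$ is an Eudave-Mu\~noz knot and $r$ is its half-integral toroidal slope. In particular, $\pi_1(K(r))$ is infinite.
\end{cor}

\begin{proof}
By geometrization, a closed orientable $3$-manifold that is not hyperbolic is reducible, toroidal or Seifert fibered. Apply \cite{GL1}, \cite{GL3} and Theorem \ref{main}.
\end{proof}

\section{A sample calculation}

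The last step of Proposition \ref{side2} depends on the ambient manifold being $S^3$, as its smallest instance shows. Take $k=3$ and $w_1=w_2=1$, with label $1$ on each $B_i$ and label $3$ on each $B_i'$. In the basis $x,y$ of $\pi_1(W)$ dual to $D_1,D_2$,
\[ R=x\,y^3x^3\,y\,x^3y^3,\qquad E=x^5y^{-5}. \]

Surgery on $R$ along $\omega$ gives the curves $x^{-2}y^3x^3y^3$ and $y^{-2}x^3y^3x^3$. The first is conjugate to $(x^3y^3)^2x^{-5}$. So the corresponding filling of $W[R]$ is Seifert fibered, with exceptional fibers of orders $5,5,2$ and first homology of order $35$.

Surgery along $\eta$ gives $m_1=xy^3xy^2$ and $m_2=yx^3yx^2$. The word $m_1=(xy^3)^2y^{-1}$ is primitive, so this filling is a lens space, of order $21$.

The two waves cross at most once, so their slopes have distance at most two. The wave that follows $\omega$ in $T_1$ and $\eta$ in $T_2$ can be made to miss each of them. It gives the curve $x^2y^{-2}$, and so a filling with homology of order $28$. Since $28\ne35\pm21$, the distance is exactly two.

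Thus a tunnel number one knot in this lens space has a non-integral Seifert fibered surgery of just the kind that was excluded above. The diagram $\{m_1,m_2\},\{D_1,D_2\}$ has no waves. A lens space can have such a diagram, but the $3$-sphere cannot.

\begin{thebibliography}{CGLS}

\bibitem[BGL]{BGL} K. Baker, C. McA. Gordon, J. Luecke, Obtaining genus 2 Heegaard splittings from Dehn surgery, {\em Algebr. Geom. Topol.} 13 (2013).

\bibitem[Be]{Be} J. Berge, Distinguished waves and slopes in genus two, preprint.

\bibitem[BCZ]{BCZ} M. Boileau, D. J. Collins, H. Zieschang, Genus 2 Heegaard decompositions of small Seifert manifolds, {\em Ann. Inst. Fourier} 41 (1991).

\bibitem[BZ]{BZ} S. Boyer, X. Zhang, On Culler-Shalen seminorms and Dehn filling, {\em Ann. of Math.} 148 (1998).

\bibitem[BW]{BW} M. Brittenham, Y.-Q. Wu, The classification of exceptional Dehn surgeries on 2-bridge knots, {\em Comm. Anal. Geom.} 9 (2001).

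\bibitem[CGLS]{CGLS} M. Culler, C. McA. Gordon, J. Luecke, P. Shalen, Dehn surgery on knots, {\em Ann. of Math.} 125 (1987).

\bibitem[EM]{EM} M. Eudave-Mu\~noz, Non-hyperbolic manifolds obtained by Dehn surgery on hyperbolic knots, in {\em Geometric Topology (Athens, GA, 1993)}, Amer. Math. Soc., 1997.

\bibitem[Gh]{Gh} P. Ghiggini, Knot Floer homology detects genus-one fibred knots, {\em Amer. J. Math.} 130 (2008).

\bibitem[Go]{Go} C. McA. Gordon, Dehn filling: a survey, {\em Banach Center Publ.} 42 (1998).

\bibitem[GL1]{GL1} C. McA. Gordon, J. Luecke, Only integral Dehn surgeries can yield reducible manifolds, {\em Math. Proc. Cambridge Philos. Soc.} 102 (1987).

\bibitem[GL2]{GL2} C. McA. Gordon, J. Luecke, Dehn surgeries on knots creating essential tori, I, {\em Comm. Anal. Geom.} 3 (1995).

\bibitem[GL3]{GL3} C. McA. Gordon, J. Luecke, Non-integral toroidal Dehn surgeries, {\em Comm. Anal. Geom.} 12 (2004).

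\bibitem[HOT]{HOT} T. Homma, M. Ochiai, M. Takahashi, An algorithm for recognizing $S^3$ in 3-manifolds with Heegaard splittings of genus two, {\em Osaka J. Math.} 17 (1980).

\bibitem[Ic]{Ic} K. Ichihara, All exceptional surgeries on alternating knots are integral surgeries, {\em Algebr. Geom. Topol.} 8 (2008).

\bibitem[IM]{IM} A. Issa, D. McCoy, The realization problem for non-integer Seifert fibered surgeries, preprint (2018).

\bibitem[LMP]{LMP} T. Li, Y. Moriah, T. Pinsky, Tunnel number one knots satisfy the Berge Conjecture, preprint (2017).

\bibitem[MKS]{MKS} W. Magnus, A. Karrass, D. Solitar, {\em Combinatorial Group Theory}, Interscience, 1966.

\bibitem[MS]{MS} Y. Moriah, J. Schultens, Irreducible Heegaard splittings of Seifert fibered spaces are either vertical or horizontal, {\em Topology} 37 (1998).

\bibitem[OS]{OS} R. P. Osborne, R. S. Stevens, Group presentations corresponding to spines of 3-manifolds II, {\em Trans. Amer. Math. Soc.} 234 (1977).

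\bibitem[OSz1]{OSz1} P. Ozsv\'ath, Z. Szab\'o, On knot Floer homology and lens space surgeries, {\em Topology} 44 (2005).

\bibitem[OSz2]{OSz2} P. Ozsv\'ath, Z. Szab\'o, Knot Floer homology and rational surgeries, {\em Algebr. Geom. Topol.} 11 (2011).

\bibitem[ST]{ST} M. Scharlemann, A. Thompson, Unknotting tunnels and Seifert surfaces, {\em Proc. London Math. Soc.} 87 (2003).

\end{thebibliography}

\end{document}
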